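\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Two-phase harmonic maps with a singular set of minimal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lin and Wang studied energy minimizing maps into two potential wells whose traces on an interface form a minimal pair. They bounded the dimension of the singular set by $n-3$, assuming that the minimal pairs are the graph of a diffeomorphism between manifolds. We show that for real analytic wells this assumption can be dropped, and that the singular set is rectifiable with locally finite $(n-3)$-dimensional upper Minkowski content. The same holds when the wells and the constraint are arbitrary compact subanalytic sets, and also under the original assumption. For $C^\infty$ wells the assumption cannot be dropped: a minimizer may be discontinuous at every point of the interface. The main new tool is a flow that preserves a subanalytic set and contracts Euclidean distances.
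\end{abstract}

\section{Introduction}

Keller, Rubinstein and Sternberg proposed a model of phase transitions in which the potential vanishes on two disjoint compact submanifolds $N^\pm\subset\R^k$. Lin, Pan and Wang \cite{LPW} studied its static sharp interface limit. The leading term of the energy selects an area minimizing interface $\Gamma$. Under their hypotheses, the next term is the Dirichlet energy of two maps $u^\pm$ into $N^\pm$, minimized under the condition that the traces $(u^+,u^-)$ on $\Gamma$ belong to the set of minimal pairs
\begin{equation}\label{pairs}
K_{\min}=\big\{(p^+,p^-)\in N^+\times N^-:\ |p^+-p^-|=\dist(N^+,N^-)\big\}.
\end{equation}
As the minimum set of a function, $K_{\min}$ need not be a manifold. It can have crossings and cusps even when the wells are algebraic. This paper concerns the regularity of $u^\pm$ when nothing is assumed about $K_{\min}$.

We work in the following setting. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, divided into $\Omega^+$ and $\Omega^-$ by a smooth hypersurface $\Gamma$. Let $N^\pm\subset\R^k$ and
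$$K\subset\cN:=N^+\times N^-\subset\R^d,\qquad d=2k,$$
be nonempty compact sets. Consider the energy
$$E(u)=\frac12\int_{\Omega^+}|\nabla u^+|^2+\frac12\int_{\Omega^-}|\nabla u^-|^2$$
on pairs $u^\pm\in H^1(\Omega^\pm,N^\pm)$ with $(u^+,u^-)\in K$ a.e.\ on $\Gamma$. Such a pair $u$ is a \emph{minimizer} if no compactly supported change within this class lowers $E$. The \emph{singular set} $\cS(u)$ consists of the points of $\Omega^\pm\cup\Gamma$ at which $u^\pm$ has no essential limit, for either sign.

We recall the theorem of Lin and Wang \cite[Theorem 1.2]{LW}.

\medskip\noindent{\bf Theorem} A. {\it Let $N^\pm$ be smooth closed manifolds, and let $K$ be the graph of a $C^1$ diffeomorphism between connected closed $C^1$ submanifolds $M^\pm\subset N^\pm$. If $u$ minimizes $E$ for its boundary values, then $\cS(u)\cap\Gamma$ is discrete for $n=3$ and has Hausdorff dimension at most $n-3$ for $n\ge4$.}

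\medskip
Theorem A follows the interior theory of Schoen--Uhlenbeck \cite{SU} and the free boundary theory of Hardt--Lin \cite{HL} and Duzaar--Steffen \cite{DS}. For smooth targets and away from $\Gamma$, Naber and Valtorta \cite{NV1} improved the dimension bound to rectifiability and a Minkowski estimate. Constraint manifolds that are not graphs occur in the matrix valued problem of Fei--Lin--Wang--Zhang \cite{FLWZ}, and X.~Wang \cite{W} has constructed the short time heat flow for any smooth manifold $K$. Regularity for singular targets has been studied under structural hypotheses such as nonpositive curvature or a conical shape; see \cite{GS,L1,L2}.

Our main result requires one of the following two conditions.
\begin{itemize}
\item[({\bf a})] $N^+$, $N^-$ and $K$ are compact subanalytic sets.
\item[({\bf b})] $N^\pm\subset\R^k$ and $K\subset\cN$ are compact $C^1$ submanifolds without boundary.
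\end{itemize}
Condition ({\bf a}) holds for $K=K_{\min}$ whenever the wells are real analytic. Condition ({\bf b}) contains the hypothesis of Theorem A.

\begin{theorem}\label{main}
Assume $({\bf a})$ or $({\bf b})$, and let $u$ be a minimizer. Then $\cS(u)$ is relatively closed in $\Omega$, and it is empty if $n=2$. Moreover:
\begin{itemize}
\item[(i)] If $n\ge3$, then $\cS(u)$ is countably $(n-3)$-rectifiable, and for $\Omega'\Subset\Omega$,
\begin{equation}\label{mink}
\big|\{x:\dist(x,\cS(u)\cap\Omega')<r\}\big|\le Cr^3,\qquad 0<r<1.
\end{equation}
Here $C$ depends only on $\Omega',\Omega,\Gamma,N^\pm,K$ and a bound for $E(u)$. In particular $H^{n-3}(\cS(u)\cap\Omega')<\infty$.
\item[(ii)] There is $\gamma=\gamma(N^\pm,K)>0$ such that, near each point of $\Omega\setminus\cS(u)$,
$$|u^\pm(x)-u^\pm(y)|\le C\big|\log|x-y|\big|^{-\gamma},\qquad x,y\in\Omega^\pm\cup\Gamma .$$
\end{itemize}
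\end{theorem}

The estimate \eqref{mink} includes interior singularities that accumulate at $\Gamma$. It is optimal: take $N^\pm=\mathbb S^2\times\{\pm1\}$ and the minimizer $x/|x|$ of \cite{BCL} in the last three variables. If $N^+=N^-$ and $K$ is the diagonal, then $\Gamma$ plays no role. Theorem \ref{main} therefore also applies to ordinary minimizing harmonic maps into an arbitrary compact subanalytic set. To our knowledge even the dimension bound is new in that case.

The second result shows that analyticity cannot be replaced by smoothness, and that (ii) cannot be improved to H\"older continuity.

\begin{theorem}\label{examples}
Let $n\ge2$, $\Omega=B_1$ and $\Gamma=B_1\cap\{x_n=0\}$. There are disjoint embedded $2$-spheres $N^\pm\subset\R^4$, and a minimizer $u$ for $K=K_{\min}$, of each of the following kinds.
\begin{itemize}
\item[(i)] $N^\pm$ are $C^\infty$, $K_{\min}$ is the graph of a translation between connected sets, and $\cS(u)=\Gamma$.
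\item[(ii)] $N^\pm$ are real analytic, and $u^\pm$ are not H\"older continuous near any point of the $(n-2)$-dimensional set $\Gamma\cap\{x_1=0\}$.
\end{itemize}
\end{theorem}

The proof of Theorem A projects comparison maps onto the constraint and then linearizes. Neither step is available at a cusp. We construct instead a flow that preserves $\cN$ and $K$ and decreases all Euclidean distances near a given point. Deforming a minimizer by this flow gives a \L ojasiewicz inequality for its normalized energy, which replaces the usual energy decay. The closest geometric result we know is G.~Valette's Lipschitz conic structure theorem (see \cite{VV}). It gives local retractions $r_s$, $0\le s\le1$, with Lipschitz constant $Cs$. Our argument needs $C=1$, together with polynomial control of the neighborhood.

We construct the flow in \S2. Theorem \ref{main} is proved in \S3, and Theorem \ref{examples} in \S4. We do not discuss regularity at $\partial\Omega$.

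\section{Contractions of subanalytic sets}

After a dilation we may assume that $\cN$ lies in the interior of a closed ball $\BB\subset\R^d$ of diameter $1$. Conditions ({\bf a}) and ({\bf b}) will be used only through the following statement.

\begin{proposition}\label{contract}
Assume $({\bf a})$ or $({\bf b})$. There are $L\ge1$ and $\alpha\in(0,1]$ with the following property. Given $M\ge1$ and $\epsilon\in(0,1]$, there is $\delta_0>0$ such that for all $a\in K$ and $0<\delta<\delta_0$ one can find $\sigma\in[\delta,\delta^\alpha]$, a point $p\in K$ with $|p-a|\le\sigma$, and a map
$$H:[0,1]\times(\cN\cap\overline B_{M\sigma}(p))\to\cN$$
with $H(0,z)=p$, $H(1,z)=z$, $H(s,z)\in K$ for $z\in K$, and
\begin{equation}\label{H}
\begin{aligned}
|H(s,z)-H(s,z')|&\le(s+\epsilon)|z-z'|,\\
|H(s,z)-H(s',z)|&\le L(\sigma+|z-p|)\,|s-s'|.
\end{aligned}
\end{equation}
In case $({\bf a})$ one may take $\epsilon=0$. In case $({\bf b})$ one may take $\alpha=1$.
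\end{proposition}

In case ({\bf b}), cover $K$ by finitely many $C^1$ charts $\Psi$ of $\R^d$ that flatten both $\cN$ and $K$. Take $p=a$, $\sigma=\delta$ and $H(s,z)=\Psi^{-1}((1-s)\Psi(a)+s\Psi(z))$. Then $D_zH=s(I+o(1))$ uniformly as $\delta\to0$, which gives \eqref{H}.

For the rest of this section we assume ({\bf a}), and constants depend only on $\cN$ and $K$. The guiding example is the cusp $\{|z_2|\le z_1^2\}$. It is not invariant under homotheties, but it is invariant under the flow of the field $(z_i\log\frac1{|z_i|})_i$, which is strictly monotone near the origin.

\subsection{Lipschitz Stratifications}

We use Lipschitz stratifications in the sense of Mostowski \cite{Mo}. By \cite{P2,NgV} and \cite[Proposition 1.5]{P1}, there are compact subanalytic sets
$$\emptyset=X^{-1}\ne X^0\subset X^1\subset\dots\subset X^d=\BB$$
with the following properties. Each $X^j\setminus X^{j-1}$ is empty or a $C^1$ submanifold of dimension $j$. Its components are called strata, and $\cN$ and $K$ are unions of strata. Write $T_z$ for the tangent space at $z$ of the stratum through $z$, and call a vector field $Y$ \emph{stratified} if $Y(z)\in T_z$ for all $z$. Then:
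\begin{itemize}
\item[(E)] A stratified $\lambda$-Lipschitz field on a compact set lying between $X^{j-1}$ and $X^j$ extends to a stratified $C\lambda$-Lipschitz field on $\BB$.
\end{itemize}

Put $\rho_j=\dist(\cdot,X^j)$ and $\rho_{-1}=1$, so that $1\ge\rho_0\ge\dots\ge\rho_d=0$ on $\BB$. Let $j\ge1$ and $z\in X^j\setminus X^{j-1}$. Apply (E) to a field that vanishes on $X^{j-1}$ and equals a unit vector of $T_z$ at $z$. It follows that the orthogonal projections $\Pi_z$ onto $T_z$ satisfy $|\Pi_z-\Pi_{z'}|\le C|z-z'|/\rho_{j-1}(z)$ on $X^j\setminus X^{j-1}$. Hence $\rho_{j-1}\Pi$ is Lipschitz on $X^j$. Extend its columns by (E), and denote the result by $\rho_{j-1}P_j$. Set $P_0=0$.

The matrix field $P_j$ is defined on $\BB\setminus X^{j-1}$, equals $\Pi$ on $X^j\setminus X^{j-1}$, and satisfies
\begin{equation}\label{P}
P_j(z)\R^d\subset T_z,\qquad |P_j|\le C,\qquad |P_j(z)-P_j(z')|\le C\frac{|z-z'|}{\rho_{j-1}(z)}.
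\end{equation}
On $\BB\setminus X^{d-1}$ define
$$\ell_j=\log\frac{\rho_{j-1}}{\rho_j},\qquad A=\sum_{j=0}^{d-1}\ell_j\,(I-P_j).$$
Matrix inequalities will refer to quadratic forms. Comparison with a nearest point of $X^j$ gives $I-P_j\ge-C\rho_j/\rho_{j-1}$, and therefore
\begin{equation}\label{almostpos}
t\,(I-P_j)\ge-C\qquad\text{for }0\le t\le\ell_j.
\end{equation}

We also need a form of Morrey's inequality. Let $F$ be a set of at most $2^d$ points and $\rho_F=\dist(\cdot,F)$. Since $X^{d-1}$ is subanalytic of dimension less than $d$, the part of any ball of radius $s$ where $\rho_{d-1}<\eta s$ has volume at most $C\eta s^d$ \cite[Chapter 5]{YC}. So $\log_+(s/\rho_{d-1})$ and $\log_+(s/\rho_F)$ have bounded $L^{2d}$ averages on such balls. A continuous field $G$ that is locally Lipschitz off $X^{d-1}\cup F$ and has integrable derivative lies in $W^{1,1}$, because almost every line in a given direction meets $X^{d-1}\cup F$ in a finite set. For such $G$, and on any set $\overline B_s(z)\cap\BB$ with $z\in\BB$ and $s\le1$, we obtain
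\begin{equation}\label{morrey}
|DG|\le\lambda\Big(1+\log_+\frac s{\rho_{d-1}}+\log_+\frac s{\rho_F}\Big)\quad\Longrightarrow\quad\operatorname{osc}G\le C\lambda s.
\end{equation}

\subsection{A Logarithmic Vector Field}

We look for a stratified field with derivative $A+O(1)$. The first lemma produces the right derivative without tangency. The second produces tangency on finite sets.

\begin{lemma}\label{model}
There is a continuous field $Z$ on $\BB$, locally Lipschitz off $X^{d-1}$, such that $DZ=A+O(1)$.
\end{lemma}

\begin{proof}
It suffices to find, for each $j<d$, such a field $Z_j$ with $DZ_j=\ell_j(I-P_j)+O(1)$.

Let $a\in X^j\setminus X^{j-1}$ and $r=c\rho_{j-1}(a)$, with $c$ a small constant. In $B_{10r}(a)$ the set $X^j$ is a relatively closed submanifold whose tangent planes have slope at most $\frac1{10}$ over $T_a$. Each point of $X^j\cap B_{3r}(a)$ therefore lies on a graph, contained in $X^j$, over the disc of radius $3r$ about $a$ in $a+T_a$. Distinct graphs meet $a+T_a^\perp$ in distinct isolated points of $X^j\cap(a+T_a^\perp)$. By uniform finiteness in subanalytic families, their number $\nu$ is bounded independently of $a$. For $j=0$ the graphs are points.

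For $z\in B_r(a)\cap\BB$, let $\pi_i(z)$ be the point of the $i$-th graph in $z+T_a^\perp$. Set
$$t_i=|z-\pi_i|,\qquad s_i=\min(r,t_1,\dots,t_i),\qquad m_i=\log\frac{s_{i-1}}{s_i}=\log_+\frac{s_{i-1}}{t_i},$$
$$n_i=(I-P_j(\pi_i))(z-\pi_i),\qquad Z^a=\sum_{i=1}^\nu m_in_i.$$
Since $|m_in_i|\le t_i\log_+(s_{i-1}/t_i)$, the field $Z^a$ extends continuously across $X^j$, and $|Z^a|\le Cr$. The range of $D\pi_i$ is tangent to $X^j$, so \eqref{P} gives $Dn_i=I-P_j(z)+O(t_i/r)$. Also $|\nabla m_i|\le C/t_i$ and $m_it_i\le r$. Hence
$$DZ^a=\log\frac r{s_\nu}\,(I-P_j)+O(1)=\ell_j(I-P_j)+O(1),$$
because $s_\nu$ is comparable to $\rho_j$, and $r$ to $\rho_{j-1}$.

Take a Whitney partition of unity $\{\chi\}$ on $\BB\setminus X^{j-1}$ with bounded overlap, with $|\nabla\chi|\le C/\rho_{j-1}$, and with supports of diameter much smaller than $c\rho_{j-1}$. If the support of $\chi$ lies in some ball $B_r(a)$ as above, assign $Z^a$ to $\chi$. Otherwise $\ell_j=O(1)$ on that support, and we assign $0$. The resulting sum $Z_j$ has the required derivative. Since $|Z_j|\le C\rho_{j-1}$, it extends continuously by $0$ to $X^{j-1}$.
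\end{proof}

\begin{lemma}\label{finite}
For any distinct $z_1,\dots,z_\nu\in\BB$ with $\nu\le2^d$, there are $\xi_i\in T_{z_i}$ with $|\xi_i|\le C$ and
$$\Big|\xi_i-\xi_l-(z_i-z_l)\log\frac1{|z_i-z_l|}\Big|\le C|z_i-z_l|,\qquad i\neq l.$$
\end{lemma}

\begin{proof}
There are finitely many possibilities for the indices $j_i$ with $z_i\in X^{j_i}\setminus X^{j_i-1}$, so we fix them. Let $X=\prod_iX^{j_i}$, and let $f$ range over the coordinates of the differences $z_i-z_l$, regarded as functions on $X$. We use uniformization and reduction to normal crossings \cite[Theorem 0.1 and \S4]{BM}. They show that $X$ is covered by the images of finitely many analytic maps $\phi:[-1,1]^q\to X$ such that each $f\circ\phi$ is either identically zero or a monomial times a nowhere vanishing analytic function.

Write $(z_1,\dots,z_\nu)=\phi(t)$. Let $(\xi_1,\dots,\xi_\nu)$ be the derivative at $\tau=0$ of the curve
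$$\tau\mapsto\phi\big(\operatorname{sgn}(t_1)|t_1|^{1-\tau},\dots,\operatorname{sgn}(t_q)|t_q|^{1-\tau}\big).$$
This derivative is bounded. For small $\tau$ the $i$-th component of the curve stays in $X^{j_i}\setminus X^{j_i-1}$, so $\xi_i\in T_{z_i}$. Along the curve a monomial $g$ has derivative $g\log\frac1{|g|}$, and a nonvanishing factor has bounded logarithmic derivative. Thus $f$ has derivative $f\log\frac1{|f|}+O(|f|)$, where $0\log\frac10=0$. Finally, a coordinate $f$ of $z_i-z_l$ satisfies $0\le|f|\log(|z_i-z_l|/|f|)\le|z_i-z_l|$.
\end{proof}

\begin{theorem}\label{field}
There is a stratified field $V\in W^{1,1}(\BB,\R^d)$ such that $DV=A+O(1)$ and
\begin{equation}\label{loglip}
|V(z)-V(z')|\le C|z-z'|\log\frac e{|z-z'|}.
\end{equation}
\end{theorem}

\begin{proof}
We use the finiteness principle of Fefferman and Shvartsman \cite[Theorem 1.1]{FS}. It concerns a map from a metric space to the nonempty compact convex subsets of $\R^d$. If its restriction to every set of at most $2^d$ points has a $\lambda$-Lipschitz selection, then the map has a $C(d)\lambda$-Lipschitz selection.

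We claim that for any $F=\{z_1,\dots,z_\nu\}\subset\BB$ with $\nu\le2^d$ there are $v_i\in T_{z_i}$ such that $z_i\mapsto v_i-Z(z_i)$ is bounded by $C$ and $C$-Lipschitz. Granting this, the map $z\mapsto(T_z-Z(z))\cap\overline B_C(0)$ has a Lipschitz selection $f$. Then $V=Z+f$ is stratified and $DV=A+O(1)$. Since $|A|\le C\log(1/\rho_{d-1})$, \eqref{loglip} follows from \eqref{morrey}.

To prove the claim, put $t_i(z)=|z-z_i|$ and $s_i=\min(1,t_1,\dots,t_i)$. For $1\le i\le\nu$ and $0\le j\le d$ let
$$m_{ij}=\int_{[s_i,s_{i-1}]\cap[\rho_j,\rho_{j-1}]}\frac{ds}s=\log_+\frac{\min(s_{i-1},\rho_{j-1})}{\max(t_i,\rho_j)},$$
$$Y_1(z)=\sum_{i,j}m_{ij}(z)(z-z_i),\qquad Y_2(z)=\sum_{i,j}m_{ij}(z)P_j(z)(z-z_i).$$
A term is taken to be zero where $t_i=0$ or $\min(s_{i-1},\rho_{j-1})=0$. Both fields are continuous and bounded by $C$, and $Y_2$ is stratified. We have $|\nabla m_{ij}|\le2/t_i$ and $m_{ij}t_i\le\rho_{j-1}$. By \eqref{P},
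$$DY_1=\log\frac1{\rho_F}\,I+O(1),\qquad D(Y_1-Y_2)=\sum_{j<d}\Big(\sum_im_{ij}\Big)(I-P_j)+O(1).$$
The term $j=d$ is absent because $P_d=I$. For $j<d$, the number $\ell_j-\sum_im_{ij}$ is the integral of $ds/s$ over $[\rho_j,\rho_{j-1}]\cap[0,\rho_F]$. Hence $G=Y_1-Y_2-Z$ satisfies
$$|DG|\le C+C\log_+(\rho_F/\rho_{d-1}).$$
Let $s=|z_i-z_l|$. On $\overline B_s(z_i)\cap\BB$ we have $\rho_F\le s$. Applying \eqref{morrey} to $G$ and to $Y_1(z)-z\log\frac1s$, we get
$$|G(z_i)-G(z_l)|\le Cs,\qquad\Big|Y_1(z_i)-Y_1(z_l)-(z_i-z_l)\log\frac1s\Big|\le Cs.$$
Take $\xi_i$ from Lemma \ref{finite} and set $v_i=\xi_i-Y_2(z_i)\in T_{z_i}$. Then
$$v_i-Z(z_i)=\big(\xi_i-Y_1(z_i)\big)+G(z_i),$$
and both terms are bounded and $C$-Lipschitz on $F$.
\end{proof}

\subsection{Proof of Proposition \ref{contract} in Case (a)}

Let $b\ge8$ be a large number, to be fixed below. The constants $C$ in this proof do not depend on $b$. Put $\alpha=b^{-d}$ and $\sigma_j=\delta^{b^{j-d}}$. Let $j\in\{0,\dots,d\}$ be the least index with $\rho_j(a)\le\sigma_j$, and let $p\in X^j$ be a point nearest to $a$. Set
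$$\sigma=\sigma_j,\qquad s=\sigma^{1/b},\qquad\tau=\log\frac1\sigma,\qquad\lambda=\log\frac1s=\frac\tau b.$$
By the choice of $j$, $\rho_{j-1}(a)>s$. For small $\delta$ we have $\lambda\ge1$, the ball $B=\overline B_{\sqrt\sigma}(p)$ lies in the interior of $\BB$ and contains $\overline B_{M\sigma}(p)$, and
\begin{equation}\label{onB}
\rho_{j-1}\ge s/2,\qquad\rho_j\le\sqrt\sigma\qquad\text{on }B.
\end{equation}

\emph{Step 1: there is a stratified $C\lambda$-Lipschitz field $V'$ with $V'(p)=V(p)$.}
Let $p_j=p$, and let $p_{i-1}\in X^{i-1}$ be a point nearest to $p_i$. We construct stratified $C\lambda$-Lipschitz fields $V_i$ with $|V(p_i)-V_i(p_i)|\le C\lambda s$. Since $V$ vanishes on $X^0$, we take $V_0=0$. Given $V_{i-1}$, let $h=|p_i-p_{i-1}|=\rho_{i-1}(p_i)$ and $v=V(p_i)-V_{i-1}(p_i)\in T_{p_i}$. By \eqref{loglip}, $|v|\le C\lambda(h+s)$. If $h<s/2$, put $V_i=V_{i-1}$. Otherwise put $V_i=V_{i-1}+h^{-1}\rho_{i-1}P_iv$, so that $V_i(p_i)=V(p_i)$. For $i=j\ge1$ the second case occurs, by \eqref{onB}. Take $V'=V_j$.

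\emph{Step 2: a monotone field.}
Near $B$ define the stratified field
$$W(z)=\frac8\tau\Big(V(z)-V'(z)+\frac\tau4P_j(z)(z-p)\Big).$$
By \eqref{onB}, $\sum_{i<j}\ell_i\le\lambda+1$ on $B$. If $j<d$, we also have $\ell_j\ge\tau/4$ on $B$ for small $\delta$. Thus \eqref{almostpos} gives
$$DV\ge\frac\tau4(I-P_j)-C\lambda\qquad\text{a.e. on }B.$$
This holds for $j=d$ as well, since $P_d=I$. The derivative of $P_j(z)(z-p)$ is $P_j+O(\sqrt\sigma/s)$. Therefore $DW\ge2-C/b-C\sqrt\sigma/s\ge1$, once $b$ is fixed large and $\delta$ is small. Together with $W(p)=0$ and \eqref{loglip}, this yields
\begin{equation}\label{monotone}
(W(z)-W(z'))\cdot(z-z')\ge|z-z'|^2,\qquad|W(z)|\le L(\sigma+|z-p|)\qquad\text{on }B.
\end{equation}

\emph{Step 3: the flow.}
By \eqref{loglip} and Osgood's criterion, integral curves of $-W$ are unique in both time directions. By Peano's theorem on each stratum, every point lies on a local integral curve inside its stratum. So the set of times that an integral curve spends in a given stratum is open, and the curve never changes stratum.

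By \eqref{monotone}, the forward flow $\varphi_t$ maps $B$ into itself, fixes $p$, and is $e^{-t}$-Lipschitz. From $|\varphi_{t+h}(z)-\varphi_t(z)|\le e^{-t}|\varphi_h(z)-z|$ we get $|\partial_t\varphi_t(z)|\le e^{-t}|W(z)|$. The flow preserves $\cN$ and $K$, and so $p=\lim_{t\to\infty}\varphi_t(a)\in K$. The map defined by $H(e^{-t},z)=\varphi_t(z)$ and $H(0,z)=p$ satisfies \eqref{H} with $\epsilon=0$. \qed

\section{Proof of Theorem \ref{main}}

Consider a ball contained in $\Omega^\pm$, cut by a hyperplane through its center. There $u^\pm$ is a minimizer in our sense, with constraint the diagonal of $N^\pm\times N^\pm$. These data again satisfy ({\bf a}) or ({\bf b}). It therefore suffices to prove the theorem near a point of $\Gamma$. For the same reason, each statement below about balls centered on $\Gamma$ has an \emph{interior version}, for balls $B_r(x)$ with $r$ at most a small multiple of $\dist(x,\Gamma)$.

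We work in a small neighborhood of a point of $\Gamma$, in which the nearest point projection $x\mapsto\bar x\in\Gamma$ is smooth and the reflection $x^*=2\bar x-x$ is $2$-Lipschitz. All centers lie in this neighborhood, and all radii are less than a small $r_0$. We shrink both finitely many times without comment. Constants may depend on the data and on a bound for $E(u)$. We write $\nabla u=\nabla u^\pm$ on $\Omega^\pm$.

\subsection{Boundary Monotonicity Inequality}

Let $\nu$ be the unit normal of $\Gamma$ pointing into $\Omega^+$. For $x_0\in\Gamma$, let $g$ parametrize $\Gamma$ as a graph over its tangent plane, with $g(0)=x_0$. As in \cite{W}, we fold the two phases into one map. For $y=(y',y_n)\in B_1$ and $x=g(ry')$, set
$$U_{x_0,r}(y)=\big(u^+(x+r|y_n|\nu(x)),\ u^-(x-r|y_n|\nu(x))\big).$$
Call $U\in H^1(B_1,\cN)$ \emph{admissible} if it is even in $y_n$ and its trace on $\{y_n=0\}$ lies in $K$. With $\overline U$ the mean of $U$ on $B_1$, write
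$$\cE(U)=\int_{B_1}|\nabla U|^2,\qquad\cW(U)=\int_{B_1}|U-\overline U|^2,\qquad\cD(U)=\int_{B_1}|y\cdot\nabla U|^2.$$
The rescaled coordinates distort the metric by $O(r)$. Hence $U=U_{x_0,r}$ satisfies, with $\omega=Cr$,
\begin{equation}\label{almost}
\cE(U)\le\cE(\widetilde U)+\omega\,\cE(U)\quad\text{for all admissible $\widetilde U$ with $\widetilde U=U$ on $\partial B_1$.}
\end{equation}
For $n\ge3$, comparison with $U(y/|y|)$ shows that $e^{Cr}\cE(U_{x_0,r})$ is nondecreasing in $r$, as in \cite[\S2.2]{LW}. Combining this with its interior version, we find $\Lambda$ such that
\begin{equation}\label{Lambda}
r^{2-n}\int_{B_r(x)}|\nabla u|^2\le\Lambda
\end{equation}
for all centers $x$. For $n=2$ this bound is trivial.

To obtain a monotone quantity at centers off $\Gamma$, we add a reflected ball, following Gr\"uter and Jost \cite{GJ}. Fix a smooth nonincreasing function $\phi$ with $\phi\ge1$ and $\phi'\le-1$ on $[0,1]$, and $\phi=0$ on $[4,\infty)$. Let $\phi_{x,r}(y)=\phi(|y-x|^2/r^2)$ and
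$$\theta(x,r)=r^{2-n}\int(\phi_{x,r}+\phi_{x^*,r})|\nabla u|^2+C_0r.$$

\begin{lemma}\label{mono}
For a suitable $C_0\ge1$, the function $\theta(x,\cdot)$ is increasing, and
\begin{equation}\label{drop}
r+r^{-n}\!\int_{B_r(x)}\!|(y-x)\cdot\nabla u|^2+r^{-n}\!\int_{B_r(x^*)}\!|(y-x^*)\cdot\nabla u|^2\le C\big(\theta(x,2r)-\theta(x,r)\big).
\end{equation}
If $|v|\le r$ and $v^*$ is the image of $v$ under the differential at $x$ of the reflection, then
\begin{equation}\label{space}
|v\cdot\nabla_x\theta(x,r)|\le Cr+C\Big(r^{-n}\int_{B_{2r}(x)}|v\cdot\nabla u|^2+r^{-n}\int_{B_{2r}(x^*)}|v^*\cdot\nabla u|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I(X)=\int(|\nabla u|^2\operatorname{div}X-2\,\partial_iu\cdot\partial_ju\,\partial_iX_j)$. If $X$ has compact support and is tangent to $\Gamma$, then composition with its flow respects the constraints, so $I(X)=0$. Consider
$$X_1=\phi_{x,r}\,(y-x)+\phi_{x^*,r}\,(y-x^*),\qquad X_2=\phi_{x,r}\,v+\phi_{x^*,r}\,v^*.$$
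They satisfy $|D^lX_i|\le Cr^{1-l}$ for $l\le2$.

Suppose their support meets $\Gamma$, so that $|x-\bar x|\le2r$. Then $v^*$ differs by $O(r^2)$ from the mirror image of $v$ in the tangent plane at $\bar x$. Up to this error, both fields are symmetric about that plane and hence tangent to it. Thus $h=X_i\cdot\nu$ satisfies $|h|+r|\nabla_\Gamma h|\le Cr^2$ on $\Gamma$. Subtract from $X_i$ the field $h(\bar y)\nu(\bar y)$, cut off at distance $r$ from $\Gamma$. The result is tangent to $\Gamma$, and the subtracted field has derivative $O(r)$. By \eqref{Lambda}, in all cases $|I(X_i)|\le Cr^{n-1}$.

Direct computation, with each sum taken over $(x,v)$ and $(x^*,v^*)$, gives
\begin{align*}
\partial_r\theta&=C_0-r^{1-n}I(X_1)+4r^{-n-1}\sum\int\big|\phi'(|y-x|^2/r^2)\big|\,|(y-x)\cdot\nabla u|^2,\\
v\cdot\nabla_x\theta&=-r^{2-n}I(X_2)-2r^{2-n}\sum\int(v\cdot\nabla u)\cdot(\nabla\phi_{x,r}\cdot\nabla u).
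\end{align*}
Choose $C_0$ so that $C_0-r^{1-n}I(X_1)\ge1$. Integrating the first identity gives \eqref{drop}. The second identity and \eqref{Lambda} give \eqref{space}.
\end{proof}

\subsection{Boundary Extension Lemma}

The next lemma is a variant of the grid constructions in \cite{SU,HL,Lu}. It needs no projection onto $\cN$ or $K$. Put $c_n=1/(4\sqrt n)$. For an admissible $U$ we abbreviate $\cE=\cE(U)$, and likewise $\cW$ and $\cD$, and we set $\eta=(\cW\cE)^{1/4}$.

\begin{lemma}\label{extension}
Let $U$ be admissible and $0<\lambda<c_n/4$. There are a box $Q$ with $B_{c_n}\subset Q\Subset B_1$, a point $a\in K$, and a constant $C_\lambda=C(n,\lambda)$ with the following property. Suppose $T:\cN\to\cN$ is $L'$-Lipschitz with $L'\ge1$, $T(K)\subset K$, and $T(z)=z$ for $|z-a|\le C_\lambda\eta$. Then there is an admissible $\widetilde U$, equal to $U$ outside $Q$, with
$$\int_Q|\nabla\widetilde U|^2\le\int_Q|\nabla(T\circ U)|^2+C(n)L'^2\lambda\,\cE.$$
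\end{lemma}

\begin{proof}
For $h\in(\lambda/4,3\lambda/4)^n$ consider the grid of hyperplanes $y_i=\pm(h_i+l\lambda)$, $l=0,1,\dots$. Let $Q=\{|y_i|<h_i+l_0\lambda\text{ for all }i\}$, where $c_n\le l_0\lambda\le2c_n$. The grid divides $\partial Q$ into cells with sides comparable to $\lambda$. Each cell is either disjoint from $\{y_n=0\}$ or symmetric about it. Let $\Sigma_j$ be the $j$-skeleton of $\partial Q$.

For almost every $h$, the restrictions of $U$ to the cells of positive dimension are in $H^1$, have compatible traces, and have traces in $K$ on $\{y_n=0\}$. This follows from Fubini's theorem applied to a rapidly convergent sequence of smooth approximations of $U$. Averaging over $h$ and $l_0$, we may also arrange that
$$\int_{\Sigma_j}|\nabla U|^2\le C\lambda^{j+1-n}\cE\quad(1\le j\le n-1),\qquad\int_{\Sigma_1}|U-\overline U|^2\le C\lambda^{2-n}\cW.$$
The Sobolev inequality on each edge, with $\cW\le C\cE$, gives $|U-\overline U|\le\frac12C_\lambda\eta$ on $\Sigma_1$. Let $a\in K$ be the value of $U$ at a point of $\Sigma_1\cap\{y_n=0\}$. Then $T\circ U=U$ on $\Sigma_1$.

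Define a map on $\partial Q\times[0,\lambda]$ as follows. It equals $U$ on $\partial Q\times\{0\}$ and $T\circ U$ on $\partial Q\times\{\lambda\}$. On $\Sigma_1\times[0,\lambda]$ it is independent of the second variable. For $j=2,\dots,n-1$ and each $j$-cell $F$, extend it to $F\times[0,\lambda]$ homogeneously of degree zero about the center. As $j+1\ge3$, the energy of this extension is at most $C\lambda$ times the energy on the boundary of $F\times[0,\lambda]$. By induction, the energy on $\Sigma_j\times[0,\lambda]$ is at most $CL'^2\lambda^{j+2-n}\cE$. The construction is even in $y_n$. The center of a symmetric cell lies on $\{y_n=0\}$, so the trace there stays in $K$.

Transfer this map to $Q\setminus(1-\lambda)Q$ by $(y,t)\mapsto(1-t)y$. On $(1-\lambda)Q$ put $\widetilde U(y)=T(U(y/(1-\lambda)))$.
\end{proof}

We now use Proposition \ref{contract} twice. The first use shows that little energy is carried by values far from $p$. The second contracts the remaining values.

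\begin{lemma}\label{compare}
Let $\kappa>0$ and $\epsilon\in(0,1]$; in case $({\bf a})$ we also allow $\epsilon=0$. Let $U$ be admissible and satisfy \eqref{almost}. If $\eta$ is sufficiently small, depending on $\kappa$ and $\epsilon$, then for $0<t\le1$,
\begin{equation}\label{key}
\int_{B_{c_n/2}}|\nabla U|^2\le\Big(\kappa+C\,\frac{\omega+\epsilon}t\Big)\cE+C_\kappa\big(\eta^\alpha\cD^{1/2}+t\eta^{2\alpha}\big).
\end{equation}
Here $C$ is independent of $\kappa$ and $\epsilon$, and $C_\kappa$ is independent of $\epsilon$.
\end{lemma}

\begin{proof}
We may assume $\eta>0$. Let $J$ be a large integer and $\lambda=1/J$. Take $Q$ and $a$ from Lemma \ref{extension}. Apply Proposition \ref{contract} with $\delta=C_\lambda\eta$ and $M=2^{J+1}$. For one of the radii $R=2^i\sigma$, $1\le i\le J$, we have
$$\int_{\{R<|U-p|<2R\}}|\nabla U|^2\le\cE/J.$$
Let $\chi(z)=\min\{1,(2-|z-p|/R)_+\}$. Put $T(z)=H(\chi(z),z)$ for $|z-p|\le2R$, and $T(z)=p$ otherwise. By \eqref{H}, $T$ is $5L$-Lipschitz. It maps $K$ into $K$. It is the identity for $|z-p|\le R$, and in particular for $|z-a|\le\delta$. Lemma \ref{extension} and \eqref{almost} now give
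\begin{equation}\label{tail}
\int_{Q\cap\{|U-p|>R\}}|\nabla U|^2\le C(J^{-1}+\omega)\cE.
\end{equation}

Let $0\le\zeta\le1$ be a radial cutoff, equal to $1$ on $B_{c_n/2}$ and supported in $B_{c_n}$. Define $\widetilde U=H(1-t\zeta\chi(U),U)$ where $|U-p|\le2R$, and $\widetilde U=U$ elsewhere. This map is admissible. By \eqref{H}, its derivative in a direction $v$ satisfies
$$|\partial_v\widetilde U|\le\big(1-t\zeta+\epsilon+Ct\,\mathbf 1_{\{|U-p|>R\}}\big)|\partial_vU|+CRt|\partial_v\zeta|\qquad\text{a.e. in }B_{c_n}.$$
The last term vanishes for directions orthogonal to $y$. Hence
$$|\nabla\widetilde U|^2\le\big(1-t\zeta+C\epsilon+Ct\,\mathbf 1_{\{|U-p|>R\}}\big)|\nabla U|^2+CRt|y\cdot\nabla U|+CR^2t^2.$$
Integrate over $B_{c_n}$, use \eqref{almost} and \eqref{tail}, and divide by $t$:
$$\int\zeta|\nabla U|^2\le C\Big(\frac1J+\frac{\omega+\epsilon}t\Big)\cE+CR\,\cD^{1/2}+CR^2t.$$
Choose $J$ with $C/J\le\kappa$, and note that $R\le M\delta^\alpha$.
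\end{proof}

\subsection{Small Energy Regularity}

\begin{lemma}\label{small}
There are $\epsilon_0,c>0$ such that, if $x_0\in\Gamma$ and $\theta(x_0,r)\le\epsilon_0$, then $u^\pm$ satisfy the estimate of Theorem \ref{main}(ii) in $B_{cr}(x_0)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a \L ojasiewicz inequality.}
Let $q=c_n/32$, $f=\theta(x_0,r)\le1$ and $\Delta=f-\theta(x_0,qr)$. For $U=U_{x_0,r/4}$, the definition of $\theta$, the Poincar\'e inequality and \eqref{drop} give
$$\cE+\eta^2\le Cf,\qquad r+\cD\le C\Delta,\qquad f-\Delta\le C\int_{B_{c_n/2}}|\nabla U|^2+Cr.$$
Apply \eqref{key} with $t=t_0f^{1-\alpha}$, where $0<t_0\le1$. In case ({\bf a}) we take $\epsilon=0$, and in case ({\bf b}) we have $\alpha=1$. So $\epsilon f^\alpha=\epsilon f$ in both cases. For $f$ small we obtain
$$f-\Delta\le C\Big(\kappa+C_\kappa t_0+\frac\epsilon{t_0}\Big)f+CC_\kappa f^{\alpha/2}\Delta^{1/2}+\frac C{t_0}\Delta.$$
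Fix $\kappa$, then $t_0$, then $\epsilon$, so that the first term is at most $f/2$. Since $\Delta\le f\le1$, we conclude that
\begin{equation}\label{loj}
\theta(x_0,r)^{2-\alpha}\le C\big(\theta(x_0,r)-\theta(x_0,qr)\big)
\end{equation}
whenever $\theta(x_0,r)$ is small enough. By monotonicity, \eqref{loj} then holds at all smaller radii. Decreasing $\alpha$ if necessary, we may use the same exponent in the interior version.

\emph{Step 2: convergence of the means.}
We sum \eqref{loj} in the manner of \L ojasiewicz and Simon \cite{Si}. Let $f_l=\theta(x_0,q^lr)$ and $\Delta_l=f_l-f_{l+1}$. From $f_l^2\le C\Delta_l$ we get $f_l\le C/(l+1)$. By \eqref{loj} and concavity,
$$\Delta_l^{1/2}\le Cf_l^{\alpha/2-1}\Delta_l\le C\big(f_l^{\alpha/2}-f_{l+1}^{\alpha/2}\big).$$
The quantity $s\frac d{ds}\overline U_{x_0,s}$ is the mean of $y\cdot\nabla U_{x_0,s}$. By \eqref{drop} it is $O(\Delta_l^{1/2})$ for $q^{l+1}r\le4s\le q^lr$. Hence $\overline U_{x_0,s}$ has a limit as $s\to0$, which we take as the value of $(u^+,u^-)$ at $x_0$. With the Poincar\'e inequality, we obtain for $s\le r/16$
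\begin{equation}\label{means}
s^{-n}\int_{B_s(x_0)\cap\Omega^\pm}|u^\pm-u^\pm(x_0)|\le C\theta(x_0,8s)^{\alpha/2},\qquad\theta(x_0,8s)\le\frac C{\log(r/s)}.
\end{equation}

\emph{Step 3: nearby centers.}
Let $x\in B_{cr}(x_0)\cap(\Omega^\pm\cup\Gamma)$ and $h=|x-\bar x|$. Since $\theta(\bar x,r/4)\le C\epsilon_0$, we may apply \eqref{means} at $\bar x$. If $h>0$, the interior version of $\theta$ at $x$, at a radius comparable to $h$, is at most $C\theta(\bar x,2h)$. So the interior version of \eqref{means} applies at $x$. We claim that
\begin{equation}\label{means2}
s^{-n}\int_{B_s(x)\cap\Omega^\pm}|u^\pm-u^\pm(x)|\le C\big(\log(r/s)\big)^{-\alpha/2},\qquad s\le4cr.
\end{equation}
If $s$ is less than a small multiple of $h$, this follows from the interior version, since $\min\{1/\log\frac rh,\,1/\log\frac hs\}\le2/\log\frac rs$. Comparing the estimates at $x$ and $\bar x$ at radii comparable to $h$ gives $|u^\pm(x)-u^\pm(\bar x)|\le C(\log\frac rh)^{-\alpha/2}$. For the remaining $s$ we have $B_s(x)\subset B_{Cs}(\bar x)$, so \eqref{means2} follows from \eqref{means} at $\bar x$.

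Finally, apply \eqref{means2} at two points $x,y$ with $s=2|x-y|$. This proves the lemma with $\gamma=\alpha/2$.
\end{proof}

\begin{corollary}\label{osc}
There is $\epsilon_1>0$ such that, if $x_0\in\Gamma$, $r\le\epsilon_1$ and $\cW(U_{x_0,r})\le\epsilon_1$, then the estimate of Theorem \ref{main}(ii) holds in $B_{\epsilon_1r}(x_0)$.
\end{corollary}

\begin{proof}
By \eqref{Lambda}, $\cD\le\cE\le C\Lambda$. Apply \eqref{key} with $t=1$, choosing first $\kappa$ and $\epsilon$, and then $\epsilon_1$, small. This gives $\theta(x_0,c_nr/8)\le\epsilon_0$.
\end{proof}

At a point outside $\cS(u)$, the hypothesis of the corollary, or of its interior version, holds for small $r$. So $\cS(u)$ is closed, and Theorem \ref{main}(ii) follows. If $n=2$, then $\theta(x,r)\to0$ as $r\to0$, so $\cS(u)=\emptyset$.

\subsection{Size of the Singular Set}

Let $n\ge3$, $m=n-3$ and $\cS=\cS(u)$. We follow the method of Naber and Valtorta \cite{NV1,NV2}, arranged so that strong compactness of minimizers is not needed.

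\begin{lemma}\label{nondeg}
There is $c_0>0$ such that $r^{2-n}\int_{B_r(x)}|\nabla_Pu|^2\ge c_0$ for all $x\in\cS$, all $r\le r_0$, and all subspaces $P$ of dimension $n-2$.
\end{lemma}

\begin{proof}
We claim that for some $\tau>0$ the conditions $x_0\in\Gamma$, $r\le\tau$ and $r^{2-n}\int_{B_r(x_0)}|\nabla_Pu|^2\le\tau$ imply $\cS\cap B_{\tau r}(x_0)=\emptyset$.

If not, there are counterexamples $u_i,x_i,r_i$ with $\tau=1/i$ and the same $\Lambda$. A subsequence of the folded maps $U_i=U_{x_i,r_i/2}$ converges to some $U=(U^+,U^-)$, weakly in $H^1$ and strongly in $L^2$. On the half ball $B_1^+$, each of $U^\pm$ is invariant along an $(n-2)$-dimensional subspace. For small $s$ there are at least $cs^{2-n}$ disjoint translates of $B_s^+$ along that subspace inside $B_1^+$, and their union has measure $O(s^2)$. Hence $s^{2-n}\int_{B_s}|\nabla U|^2\to0$ as $s\to0$. By the Poincar\'e inequality there is $s>0$ such that $\cW(U_i(s\,\cdot))\le\epsilon_1$ for all large $i$. This contradicts Corollary \ref{osc}, and the claim follows.

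Now let $x\in\cS$. If $|x-\bar x|<\tau r/2$, apply the claim to $B_{r/2}(\bar x)$. Otherwise apply its interior version to a ball about $x$ of radius comparable to $\tau r$.
\end{proof}

For a finite measure $\mu$ put
$$\beta_\mu(x,r)^2=\inf_P\,r^{-m-2}\int_{B_r(x)}\dist(y,P)^2\,d\mu(y),$$
where $P$ ranges over the affine $m$-planes.

\begin{lemma}\label{beta}
For $x\in\cS$,
$$\beta_\mu(x,r)^2\le Cr^{-m}\int_{B_r(x)}\big(\theta(y,4r)-\theta(y,2r)\big)\,d\mu(y).$$
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure on $B_r(x)$. Let $y_0$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of its covariance matrix, with orthonormal eigenvectors $e_i$. For a.e.\ $z$,
$$\sum_i\lambda_i|e_i\cdot\nabla u(z)|^2=\int|(y-y_0)\cdot\nabla u(z)|^2d\mu(y)\le\int|(y-z)\cdot\nabla u(z)|^2d\mu(y).$$
Integrate over $z\in B_r(x)\subset B_{2r}(y)$. By Lemma \ref{nondeg} and \eqref{drop},
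$$c_0r^{n-2}\lambda_{m+1}\le Cr^n\int\big(\theta(y,4r)-\theta(y,2r)\big)\,d\mu(y).$$
Since $r^{m+2}\beta_\mu(x,r)^2=\sum_{i>m}\lambda_i\le3\lambda_{m+1}$, the lemma follows.
\end{proof}

We say that $y_0,\dots,y_m$ are \emph{$s$-independent} if each $y_i$, $i\ge1$, has distance at least $s$ from the affine span of $y_0,\dots,y_{i-1}$.

\begin{lemma}\label{pinch}
Given $\rho,\kappa>0$, there is $\delta>0$ with the following property. Let $x\in\cS$, and let $y_0,\dots,y_m\in B_r(x)$ be $\rho r$-independent with $\theta(y_i,32r)-\theta(y_i,r)\le\delta$. Then $|\theta(x,r)-\theta(y_0,r)|\le\kappa$.
\end{lemma}

\begin{proof}
By \eqref{drop}, $r\le C\delta$ and
\begin{equation}\label{radial}
\int_{B_{8r}(x)}|(z-y_i)\cdot\nabla u|^2dz+\int_{B_{8r}(x^*)}|(z-y_i^*)\cdot\nabla u|^2dz\le C\delta r^n.
\end{equation}
Let $y_0+P$ be the affine span of the $y_i$, and let $x'$ be the projection of $x$ onto it. Write $x'=\sum c_iy_i$ with $\sum c_i=1$ and $|c_i|\le C_\rho$, and put $|x-x'|=hr$. Taking linear combinations in \eqref{radial} gives
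$$\int_{B_{8r}(x)}\big(|(z-x')\cdot\nabla u|^2+r^2|\nabla_Pu|^2\big)\le C_\rho\delta r^n.$$
If $h>0$, apply Lemma \ref{nondeg} to $P\oplus\R(x-x')$ on $B_{chr}(x)$, where $c$ is a small constant. Writing $x-x'=(z-x')-(z-x)$ and using \eqref{Lambda}, we get $c_0\le C_{\rho,c}\,\delta h^{-n}+2\Lambda c^2$. Fix $c$ with $2\Lambda c^2\le c_0/2$. Then $h^n\le C_\rho\delta$.

Let $v=x-y_0=\sum c_i(y_i-y_0)+O(hr)$. At each point of the segment from $y_0$ to $x$ we have $v^*=\sum c_i(y_i^*-y_0^*)+O(hr+C_\rho r^2)$. Integrating \eqref{space} along this segment and using \eqref{radial} and \eqref{Lambda}, we obtain
$$|\theta(x,r)-\theta(y_0,r)|\le C_\rho(r+h+\delta^{1/2}).$$
The right side tends to $0$ with $\delta$.
\end{proof}

We next use the discrete Reifenberg theorem \cite[Theorem 3.4]{NV1}, which is elementary when $m=0$. It provides $\delta_R(n)>0$ and $D(n)$ with the following property. Suppose the balls $B_{t_i/2}(y_i)$ are disjoint, $y_i\in B_t(z)$, $t_i\le t$, and $\mu=\sum t_i^m\delta_{y_i}$. If
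\begin{equation}\label{reif}
\int_{B_r(x)}\int_0^r\beta_\mu(y,\tau)^2\,\frac{d\tau}\tau\,d\mu(y)\le\delta_Rr^m\qquad\text{for all }B_r(x)\subset B_{2t}(z),
\end{equation}
then $\sum t_i^m\le Dt^m$.

\begin{lemma}\label{pack}
There is $\kappa_0>0$ with the following property. Suppose finitely many points $y_i\in\cS$ lie in a ball of radius $s$, that $0<t_i\le s/64$, and that
$$|y_i-y_l|\ge\max(t_i,t_l)\quad(i\ne l),\qquad\theta(y_i,s)-\theta(y_i,2t_i)\le\kappa_0.$$
Then $\sum t_i^m\le C(n)s^m$.
\end{lemma}

\begin{proof}
Let $\mu_t=\sum_{t_i\le t}t_i^m\delta_{y_i}$. We show that $\mu_t(B_t(z))\le Dt^m$ for all $z$ and all $t=2^{-l}s\le s/64$. The lemma follows from the case $t=s/64$. The assertion is trivial for small $t$, so assume it for all smaller dyadic values. A covering argument and the separation of the points then give
\begin{equation}\label{rough}
\mu_\tau(B_{2\tau}(y))\le C(n)\tau^m\qquad\text{for all $y$ and all }\tau\le2t.
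\end{equation}
Let $\mu$ be the restriction of $\mu_t$ to $B_t(z)$. If $y_i\in\operatorname{spt}\mu$ and $\beta_\mu(y_i,\tau)\ne0$, then $B_\tau(y_i)$ contains a second point. In that case $t_l<\tau$ for every $y_l$ in this ball, including $y_i$. By Lemma \ref{beta}, Fubini's theorem and \eqref{rough}, the left side of \eqref{reif} is at most
$$C\sum_{y_l\in B_{2r}(x),\ t_l\le r}t_l^m\int_{t_l}^r\big(\theta(y_l,4\tau)-\theta(y_l,2\tau)\big)\frac{d\tau}\tau\le C\kappa_0r^m.$$
For small $\kappa_0$ this gives \eqref{reif} and completes the induction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(i).}
Fix $r>0$ and a finite $r$-separated set $Y\subset\cS$. For $\Theta\in\R$ let
$$\mathfrak n(\Theta)=\sup_{x,\ r\le s\le r_0}\Big(\frac rs\Big)^m\#\{y\in Y\cap B_s(x):\theta(y,s)\le\Theta\}.$$
This number is finite, and it vanishes for $\Theta\le0$. Let $\rho<1/2$ be a dimensional constant to be chosen. Take $\delta\le\kappa_0/2$ from Lemma \ref{pinch} with $\kappa=\kappa_0/2$. We claim that
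\begin{equation}\label{rec}
\mathfrak n(\Theta)\le C(n,\rho)+C(n)\,\mathfrak n(\Theta-\delta)+C(n)\rho\,\mathfrak n(\Theta).
\end{equation}

Let $Y'=\{y\in Y\cap B_s(x):\theta(y,s)\le\Theta\}$. We may assume $s\ge128r$, since otherwise $\#Y'\le C(n)$. For $y\in Y'$ and $t=2^{-l}s\le s/64$, call $(y,t)$ \emph{good} if the set
$$F(y,t)=\{z\in Y'\cap B_t(y):\theta(z,t)>\Theta-\delta\}$$
contains $m+1$ points that are $\rho t$-independent. In that case $\theta(y,t)\ge\Theta-\kappa_0$, by Lemma \ref{pinch}. Let $t_y$ be the largest such $t$ for which $t<2r$ or $(y,t)$ is not good. Then $t_y\ge r$.

Choose points $y_i\in Y'$ successively, each time taking a point not yet covered for which $t_i=t_{y_i}$ is largest, until the balls $B_{t_i}(y_i)$ cover $Y'$. Then $|y_i-y_l|\ge\max(t_i,t_l)$. At most $C(n)$ of the radii equal $s/64$. For the others $(y_i,2t_i)$ is good. Lemma \ref{pack} therefore gives $\sum t_i^m\le C(n)s^m$.

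We now count the points of $Y'$ in $B_{t_i}(y_i)$. If $\rho t_i<r$, there are at most $C(n,\rho)$. Otherwise $(y_i,t_i)$ is not good. Then $F(y_i,t_i)$ lies within distance $\rho t_i$ of an $(m-1)$-plane, or is empty if $m=0$. It is covered by $C(n)\rho^{1-m}$ balls of radius $\rho t_i$, so it has at most $C(n)\rho\,\mathfrak n(\Theta)(t_i/r)^m$ points. The points outside $F(y_i,t_i)$ number at most $\mathfrak n(\Theta-\delta)(t_i/r)^m$. Summing over $i$ proves \eqref{rec}.

Fix $\rho$ with $C(n)\rho\le1/2$ and absorb the last term of \eqref{rec}. Since $\theta$ is bounded, finitely many iterations give
$$\#(Y\cap B_s(x))\le C(s/r)^m,\qquad r\le s\le r_0,$$
with $C$ independent of $Y$ and $r$. Taking $Y$ maximal, we obtain \eqref{mink}. Letting $r\to0$, we also obtain $H^m(\cS\cap B_s(x))\le Cs^m$.

Finally, let $m\ge1$, and let $\mu$ be the restriction of $H^m$ to a compact piece of $\cS$. The last bound, Lemma \ref{beta} and Fubini's theorem give, for small $r_1$,
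$$\int\int_0^{r_1}\beta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\le C\int\theta(y,4r_1)\,d\mu(y)<\infty.$$
By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $H^m$ measure for which the inner integral is finite almost everywhere is countably $m$-rectifiable. \qed

\section{Proof of Theorem \ref{examples}}

Discontinuous free boundaries of minimal surfaces were observed by Courant \cite{C}. Our examples realize a similar phenomenon with the constraint \eqref{pairs}.

Let $D\subset\mathbb S^2$ be a simply connected domain whose complement has more than one point. Let $h\ge0$ be a smooth function on $\mathbb S^2$ with $h>0$ in $D$ and $h=0$ on $\partial D$. Define
$$N^\pm=\big\{(z,\pm(1+h(z))):z\in\mathbb S^2\big\}\subset\R^4.$$
These spheres are at distance $2$, and $K_{\min}=\{((z,1),(z,-1)):h(z)=0\}$. Both are isometric to $\mathbb S^2$ with the metric $g=g_{\mathbb S^2}+dh\otimes dh$. Let $F$ be an orientation preserving conformal map of the upper half plane onto $(D,g)$. Its energy equals the area $|D|_g$, and its trace lies in $\partial D$. Put
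\begin{equation}\label{ex}
u^\pm(x)=\big(F,\pm(1+h\circ F)\big)(x_1+i|x_n|).
\end{equation}

\begin{lemma}\label{calib}
For small $r$, the map \eqref{ex} minimizes $E$ in $B_r$ for its boundary values.
\end{lemma}

\begin{proof}
By Fubini's theorem it suffices to treat $n=2$, and we treat each phase separately. Choose $r$ such that $E(F;B_r^+)<|D|_g/4$. Let $v$ be a map into $(\mathbb S^2,g)$ that equals $F$ outside $B_r^+$, has trace in $\{h=0\}$ on the real line, and satisfies $E(v;B_r^+)\le E(F;B_r^+)$.

Let $\varpi=\psi\,dA_g$, where $\psi\in C_c^\infty(D)$, $0\le\psi\le1$ and $\int\varpi>|D|_g/2$. Compose $v$ with a smooth degree one map that collapses to a point the complement of a disc $D'$, where $\operatorname{spt}\psi\subset D'\Subset D$, and is a diffeomorphism on $D'$. The composition has constant trace, so it defines an $H^1$ map between $2$-spheres. Such a map has an integer degree \cite{BN}. Thus $\int v^*\varpi$ is an integer multiple of $\int\varpi=\int F^*\varpi$. On the other hand,
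$$\Big|\int v^*\varpi-\int F^*\varpi\Big|\le E(v;B_r^+)+E(F;B_r^+)<\int\varpi.$$
So the two integrals are equal, and
$$E(v;B_r^+)\ge\int_{B_r^+}v^*\varpi=\int_{B_r^+}F^*\varpi.$$
As $\psi$ increases to $1$ on $D$, the right side tends to $E(F;B_r^+)$.
\end{proof}

After rescaling we may take $r=1$. The map $F$ differs from a Riemann map for the round metric by a quasiconformal homeomorphism of the half plane. By Mori's theorem, that homeomorphism and its inverse are H\"older continuous up to the boundary in the spherical metric. It therefore suffices to examine the ordinary Riemann map of $D$.

\medskip\noindent{\bf Proof of (i).}
We construct a bounded univalent function $f$ on the unit disc $\mathbb D$ whose oscillation at every boundary point is at least $1$. Domains of this kind are classical in Carath\'eodory's theory of prime ends.

For $\zeta\in\partial\mathbb D$ and small $\epsilon$, slit $\mathbb D$ along the arc $\{(1-\epsilon)\zeta e^{it}:0\le t\le2\pi-\epsilon\}$, and along the radial segment from the end $t=2\pi-\epsilon$ to $\partial\mathbb D$. This leaves a thin channel between the arc and $\partial\mathbb D$, open only near $\zeta$. As $\epsilon\to0$, the normalized Riemann map $\varphi_{\zeta,\epsilon}$ onto the slit disc tends to the identity locally uniformly. For $\epsilon\ll s<1/2$, the crosscut $\{|z-\zeta|=s,\ |z|<1-\epsilon\}$ separates the channel from $0$. The length--area lemma, applied to $\varphi_{\zeta,\epsilon}^{-1}$ on these crosscuts, shows that the preimage of the channel shrinks to $\zeta$.

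Let $(\zeta_l)$ be dense in $\partial\mathbb D$. Put $f_0(z)=2z$ and $f_l(z)=f_{l-1}(\varphi_{\zeta_l,\epsilon_l}(r_lz))$ with $r_l<1$. Each $f_l$ is univalent, bounded by $2$, and continuous on $\overline{\mathbb D}$. If $|f_{l-1}'(0)|>1$, then $f_{l-1}(\partial\mathbb D)$ has diameter greater than $1$. Hence, for $\epsilon_l$ and then $1-r_l$ small, there are two points of $\mathbb D$ within $1/l$ of $\zeta_l$ whose images under $f_l$ are more than $1$ apart. Choose the parameters so that $f_l$ converges locally uniformly, and so that these inequalities and $|f_l'(0)|>1$ persist in the limit. The limit is the required $f$.

Let $D$ be the image of $f(\mathbb D)$ under inverse stereographic projection, and let $h$ be smooth with zero set exactly $\partial D$. Then $K_{\min}$ is the graph of a translation between the connected sets $\partial D\times\{\pm1\}$. The maps \eqref{ex} are smooth off $\Gamma$ and have no limit at any point of $\Gamma$. \qed

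\medskip\noindent{\bf Proof of (ii).}
Let $D$ be the region between two tangent circles $\{l_1=0\}$ and $\{l_2=0\}$ on $\mathbb S^2$, where $l_1,l_2$ are affine functions, and let $h=(l_1l_2)^2$. Then $N^\pm$ are real analytic. Stereographic projection from the point of tangency, followed by a similarity, takes $D$ to the strip $\{0<\operatorname{Im}w<\pi\}$, whose Riemann map is $\log z$. As $z\to0$, the spherical distance from $\log z$ to $\infty$ is comparable to $1/|\log|z||$. Normalize $F$ so that this end of $D$ corresponds to $0$. Then $F$ is not H\"older continuous near $0$, and \eqref{ex} is not H\"older continuous near any point of $\{x_1=x_n=0\}$. \qed

\end{document}
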